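# Primary noncommutative $L_p$-spaces and operator algebras beyond type I

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L_p(M)$ is primary for $1\le p<\infty$ when $M$ is the hyperfinite factor of type $\mathrm{II}_1$ or $\mathrm{II}_\infty$, and that every separable nuclear C\*-algebra not of type I is primary. The proofs compress an arbitrary bounded operator almost to a scalar, using a randomly constructed distributional copy of the space. A separate argument shows that σ-finite type III factors, McDuff $\mathrm{II}_1$ factors, free group factors and their preduals are primary. Consequently, the predual of every infinite-dimensional separably acting hyperfinite factor is primary.

## 1. Introduction

A Banach space $X$ is *primary* if $X\simeq Y\oplus Z$ implies $X\simeq Y$ or $X\simeq Z$. Primary operator spaces are defined in the same way, using complete isomorphisms. Scalars are complex, and $R$ denotes the hyperfinite $\mathrm{II}_1$ factor.

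### Previous results

The following spaces are known to be primary:

- $C[0,1]$, by Lindenstrauss and Pełczyński [LP];
- $L_p[0,1]$ for $1\le p<\infty$, by Enflo, Maurey, Alspach–Enflo–Odell and Enflo–Starbird [Ma, AEO, ES];
- the Schatten classes and $K(\ell_2)$, by Arazy and Arias [Ara, Ari];
- $B(\ell_2)$, by Blower [Bl], and hence all infinite-dimensional separably acting injective factors, which are isomorphic to it as Banach spaces [CS].

Recent additions include $L_1(L_p)$ [LMMS] and $L_p(L_1)$ [AA]. See [AK] for a 2026 catalogue. To my knowledge, all earlier results on C\*-algebras and noncommutative $L_p$-spaces concern, up to isomorphism, algebras of type I.

The other types give different spaces. For $p\ne2$, Haagerup, Rosenthal and Sukochev [HRS] showed that $L_p(R)$ and $L_p(B(\ell_2)\bar\otimes R)$ are isomorphic neither to each other nor to an $L_p$-space of type I. Huang and Sukochev [HS] separated type III from the semifinite case. Gao, Huang and Zhu [GHZ] found continuum many isomorphism classes arising from hyperfinite type III factors.

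### New results

Say that $X$ has *scalar reduction with constant $K$* if for every $T\in B(X)$ and $\varepsilon>0$ there are $J,Q\in B(X)$ and $\lambda\in\mathbb C$ with
$$QJ=I,\qquad \|Q\|\,\|J\|\le K,\qquad \|QTJ-\lambda I\|\le\varepsilon .$$

**Theorem A.** For $1\le p<\infty$, the spaces $L_p(R)$ and $L_p(B(\ell_2)\bar\otimes R)$ have scalar reduction and are primary. The space $L_p(R)$ is also primary as an operator space.

**Theorem B.** Every separable nuclear C\*-algebra that is not of type I has scalar reduction and is primary, both as a Banach space and as an operator space.

**Theorem C.** Let $M$ be either

1. a σ-finite factor of type III, or
2. a $\mathrm{II}_1$ factor that embeds unitally in $fMf$ for nonzero projections $f$ of arbitrarily small trace.

Then $M$ and $M_*$ have scalar reduction with constant $1$ and are primary.

Case 2 includes every $\mathrm{II}_1$ factor with nontrivial fundamental group, and so every McDuff $\mathrm{II}_1$ factor. It also includes $L(\mathbb F_n)$ for $2\le n\le\infty$, whose corner of trace $1/k$ is $L(\mathbb F_{1+k^2(n-1)})$ [Vo].

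Theorems A and C, with the known case of the trace class, cover all types of hyperfinite factors.

**Corollary D.** The predual of every infinite-dimensional separably acting hyperfinite factor is primary.

I do not decide whether $L_p(M)$ is primary for $1<p<\infty$, $p\neq2$, when the factor $M$ is of type III or is not hyperfinite.

### Method

The key idea comes from Konstantos and Motakis [KM], who build on [Le, LMMS]. They choose a distributional copy of their space at random and compress the operator by the orthogonal projection onto it. Concentration removes the off-diagonal terms and stabilizes the averages that later steps will use.

Here a distributional copy is a trace-preserving \*-embedding, and Haar unitaries replace random signs. There are two obstacles. First, a new matrix block must commute with all earlier ones, so it cannot be chosen separately on each atom of the past. Second, unconditionality fails for $p=1,\infty$.

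We handle both by stabilizing an *operator* on the past algebra, namely a partial trace of $T$ over the whole relative commutant. The errors then telescope in norm, much as for the $L_1$ Haar multipliers in [LMMS]. This proves Theorems A and B. Theorem C uses a separate localization argument.

### From scalar reduction to primariness

**Lemma 1.** Suppose $X$ has scalar reduction with constant $K$. Then for every $T\in B(X)$ the identity factors through $T$ or $I-T$ with constant at most $4K$. If moreover $X$ contains a complemented copy of $\Sigma(X)$, where $\Sigma$ denotes a $c_0$-sum or an $\ell_r$-sum with $1\le r\le\infty$, then $X$ is primary.

*Proof.* Take $\varepsilon=1/4$. One of $|\lambda|$, $|1-\lambda|$ is at least $1/2$. So one of $QTJ$, $Q(I-T)J$ has an inverse of norm at most $4$.

If $X=Y\oplus Z$, apply this to the projection onto $Y$. One summand, say $Y$, then contains a complemented copy of $X$. The rest is Pełczyński's method. From $X\simeq\Sigma(X)\oplus W$ we get $X\simeq\Sigma(X)\oplus X\simeq\Sigma(X)$. Hence $X\simeq\Sigma(Y\oplus Z)\simeq X\oplus Y$. Also $Y\simeq X\oplus W'\simeq X\oplus X\oplus W'\simeq X\oplus Y$. ∎

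The same proof works for operator spaces when all the maps and estimates are completely bounded. The factorization statement also implies that $B(X)$ has a unique maximal ideal for every $X$ in Theorems A–C (see [AK, §2]).

## 2. Random matrix subalgebras

Let $A_n=M_2^{\otimes n}$, with $A_0=\mathbb C$, and let $\mathcal A=\bigcup_nA_n$. The norm closure of $\mathcal A$ is the CAR algebra $\mathfrak A$, and its tracial weak closure is $R$. All normalized traces are written $\tau$.

A *matrix subalgebra* is a unital \*-subalgebra $B\subset\mathcal A$ isomorphic to a full matrix algebra. We write $E_B$ for the trace-preserving conditional expectation onto $B$, and $E_n=E_{A_n}$. Norms of bilinear forms refer to the operator norm on the algebra. Integrals over unitary groups use Haar probability measure. Fix a free ultrafilter $\omega$ on $\mathbb N$.

A *coherent family* $\gamma$ assigns a bilinear form $\gamma^B$ on $B$ to each matrix subalgebra $B$, in such a way that $\|\gamma\|:=\sup_B\|\gamma^B\|<\infty$ and
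$$\gamma^B(a,b)=\int_{U(B'\cap C)}\gamma^C(aw,bw^*)\,dw\qquad(B\subset C,\ a,b\in B).\tag{1}$$
This is a finite-dimensional linear condition for each pair $B\subset C$. So pointwise $\omega$-limits of uniformly bounded coherent families are coherent.

For a bounded bilinear form $\beta$ on $\mathcal A$, define its *future average* by
$$\widehat\beta^{B}(a,b)=\lim_{m\to\omega}\int_{U(B'\cap A_m)}\beta(aw,bw^*)\,dw .$$
Clearly $\|\widehat\beta\|\le\|\beta\|$. The family $\widehat\beta$ is coherent. Indeed, the tensor
$$\int_{U(N)}w\otimes w^*\,dw=\frac1N\sum_{i,j}e_{ij}\otimes e_{ji}$$
is multiplicative under tensor products of matrix algebras, and $B'\cap A_m=(B'\cap C)\otimes(C'\cap A_m)$ whenever $B\subset C\subset A_m$.

We use concentration of measure on the unitary group [Me, Ch. 5]. There are absolute constants $c_1,c_2>0$ such that
$$\mathbb P(|f-\mathbb Ef|\ge t)\le c_1e^{-c_2Nt^2/L^2}\tag{2}$$
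whenever $f:U(N)\to\mathbb C$ is $L$-Lipschitz for the unnormalized Hilbert–Schmidt norm. In particular, (2) holds if $f$ is $L$-Lipschitz for the operator norm.

**Lemma 2.** Let $B$ be a matrix subalgebra, let $d\in\{2,4\}$, and let $\delta>0$. Suppose we are given finitely many bounded bilinear forms $\beta$ on $\mathcal A$, finitely many coherent families $\gamma$, and finitely many elements $z\in\mathcal A$.

Then there is a unital \*-homomorphism $\rho:M_d\to B'\cap\mathcal A$ with the following properties. Let $C$ be the algebra generated by $B$ and $\rho(M_d)$. For all the given $\beta,\gamma,z$ and all contractions $a,b\in B$ and $x,y\in M_d$,
$$\Big|\beta(a\rho(x),b\rho(y))-\beta(a,b)\tau(x)\tau(y)-\widehat\beta^{B}(a,b)\big(\tau(xy)-\tau(x)\tau(y)\big)\Big|<\delta,\tag{P}$$
$$\big|\gamma^C(a\rho(x),b\rho(y))-\gamma^B(a,b)\tau(xy)\big|<\delta,\tag{F}$$
$$\|E_Cz-E_Bz\|_\infty<\delta.\tag{E}$$

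*Proof.* **An average.** For a bilinear form $\psi$ on $M_N$, put $\operatorname{av}(\psi)=\int\psi(w,w^*)\,dw$. Conjugation by $U(N)$ is irreducible on the traceless matrices. By Schur's lemma there is a scalar $c_\psi$ with
$$\int\psi(uxu^*,uyu^*)\,du=\psi(1,1)\tau(x)\tau(y)+c_\psi\big(\tau(xy)-\tau(x)\tau(y)\big).\tag{3}$$
Put $(x,y)=(w,w^*)$ and integrate, using $\int|\tau(w)|^2dw=N^{-2}$. This gives $\operatorname{av}(\psi)=N^{-2}\psi(1,1)+(1-N^{-2})c_\psi$. Hence
$$|c_\psi-\operatorname{av}(\psi)|\le \frac{2\|\psi\|}{N^2-1}.\tag{4}$$

**The random embedding.** For large $m$, identify $B'\cap A_m$ with $M_N=M_d\otimes M_{N/d}$. Here $N\to\infty$ as $m\to\infty$. For $u\in U(N)$ let $\rho_u(x)=u(x\otimes1)u^*$, and let $C_u$ be the algebra generated by $B$ and $\rho_u(M_d)$. Fix contractions $a,b,x,y$ and put
$$f(u)=\beta(a\rho_u(x),b\rho_u(y)),\qquad g(u)=\gamma^{C_u}(a\rho_u(x),b\rho_u(y)).$$
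Since $C_u'\cap A_m=u(1\otimes M_{N/d})u^*$, coherence gives
$$g(u)=\int_{U(N/d)}\gamma^{A_m}\big(au(x\otimes w)u^*,\,bu(y\otimes w^*)u^*\big)\,dw .$$
Thus $f$ and $g$ are Lipschitz for the operator norm, with constants $4\|\beta\|$ and $4\|\gamma\|$. By (2), both $f-\mathbb Ef$ and $g-\mathbb Eg$ tend to $0$ in probability as $m\to\infty$.

**The means.** Apply (3) and (4) to $\psi=\beta(a\,\cdot\,,b\,\cdot\,)$. Since $\operatorname{av}(\psi)\to\widehat\beta^B(a,b)$ along $\omega$, the mean $\mathbb Ef$ tends along $\omega$ to the value required in (P).

Next take $\psi=\gamma^{A_m}(a\,\cdot\,,b\,\cdot\,)$. By (1), $\operatorname{av}(\psi)=\gamma^B(a,b)$. So (3) and (4) give
$$\mathbb Eg=c_\psi\tau(xy)+\frac{d^2}{N^2}\big(\psi(1,1)-c_\psi\big)\tau(x)\tau(y)\longrightarrow\gamma^B(a,b)\tau(xy).$$

By multilinearity, it suffices to obtain (P) and (F), with a smaller $\delta$, when $a,b,x,y$ range over fixed finite bases. A union bound now gives suitable $m$ and $u$.

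**The condition (E).** Add the forms $(v,v')\mapsto\tau(zv)\tau(v')$ to the list. With $b=1$ and $y=1$, (P) gives
$$\big|\tau\big((E_Cz-E_Bz)\,a\rho(x)\big)\big|=\big|\tau(za\rho(x))-\tau(za)\tau(x)\big|<\delta .$$
The dimension of $C$ is fixed in advance, so (E) follows after decreasing $\delta$. ∎

## 3. The hyperfinite $\mathrm{II}_1$ factor and the CAR algebra

In this section $X$ is $\mathfrak A$ or $L_p(R)$ with $1\le p<\infty$, with its usual operator space structure.

Every linear map $F:A_n\to A_n$ is a finite sum of maps $x\mapsto axb$ with $a,b\in A_n$. Hence $F\otimes\mathrm{id}$ acts on $X$, and we denote it again by $F$. For fixed $n$, its completely bounded norm tends to $0$ with the matrix coefficients of $F$.

The next identity replaces unconditionality. Write $\tau$ also for the map $x\mapsto\tau(x)1$ on $M_2$. Given linear maps $P,F$ on $A_n$ and $P',F'$ on $A_{n+1}=A_n\otimes M_2$, define the *errors*
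$$\Theta=P'-P\otimes\tau-F\otimes(\mathrm{id}-\tau),\qquad \Delta=F'-F\otimes\mathrm{id}.\tag{5}$$
We have $(P\otimes\tau)E_{n+1}=PE_n$ and $(F\otimes(\mathrm{id}-\tau))E_{n+1}=F(E_{n+1}-E_n)$. Therefore
$$\big[P'E_{n+1}+F'(I-E_{n+1})\big]-\big[PE_n+F(I-E_n)\big]=\Theta E_{n+1}+\Delta(I-E_{n+1}).\tag{6}$$

**Proposition 3.** For every bounded operator $T$ on $X$ and every $\varepsilon>0$, there are complete contractions $J,Q$ on $X$ and a scalar $\lambda$ with $QJ=I$ and $\|QTJ-\lambda I\|_{cb}\le\varepsilon$.

*Proof.* Put $\beta(x,y)=\tau(yT(x))$ for $x,y\in\mathcal A$. Then $\|\beta\|\le\|T\|$.

Starting from $B_0=\mathbb C$, we choose unital embeddings $\rho_n:M_2\to B_{n-1}'\cap\mathcal A$, and let $B_n$ be generated by $B_{n-1}$ and $\rho_n(M_2)$. They define a trace-preserving embedding $\pi:\mathcal A\to\mathcal A$ by
$$\pi(x_1\otimes\dots\otimes x_n)=\rho_1(x_1)\cdots\rho_n(x_n).$$

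After $n$ steps, define the *present* and *future* operators $P_n,F_n$ on $A_n$ by
$$\tau(yP_nx)=\beta(\pi x,\pi y),\qquad \tau(yF_nx)=\widehat\beta^{B_n}(\pi x,\pi y),$$
and set
$$S_n=P_nE_n+F_n(I-E_n).$$
In particular, $S_0=\mu E_0+\lambda(I-E_0)$ for some scalars $\mu,\lambda$.

Choose $\rho_{n+1}$ by Lemma 2, applied to $B_n$, $d=2$, the form $\beta$, the family $\widehat\beta$ and a basis of $A_n$. Conditions (P) and (F) say that the errors (5) between $(P_n,F_n)$ and $(P_{n+1},F_{n+1})$ have small coefficients. So, by (6) and (E), a small enough $\delta$ gives
$$\|S_{n+1}-S_n\|_{cb}\le2^{-n-1}\varepsilon,\qquad \|E_{B_{n+1}}z-E_{B_n}z\|_\infty\le2^{-n}\|z\|_\infty\quad(z\in A_n).$$

The map $\pi$ extends to a complete isometry of $X$ into itself. By the second estimate, the complete contractions $\pi^{-1}E_{B_n}$ converge pointwise on $\mathcal A$, and hence on $X$. Their limit $\pi^\dagger$ is a complete contraction satisfying
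$$\pi^\dagger\pi=I,\qquad\tau(y\,\pi^\dagger z)=\tau(\pi(y)z)\quad(y\in\mathcal A,\ z\in X).$$

By the first estimate, $S_n$ converges to an operator $S$ with $\|S-S_0\|_{cb}\le\varepsilon$. For $x,y\in A_n$ and $m\ge n$,
$$\tau(yS_mx)=\beta(\pi x,\pi y)=\tau(y\,\pi^\dagger T\pi x).$$
Hence $S=\pi^\dagger T\pi$.

It remains to remove the rank-one term of $S_0$. Identify $\mathcal A$ with $M_2\otimes\mathcal A$ and put $\sigma=\operatorname{diag}(1,-1)$. The maps
$$J_0x=\sigma\otimes x,\qquad Q_0z=(\tau\otimes\mathrm{id})((\sigma\otimes1)z)$$
are complete contractions on $X$ with $Q_0J_0=I$ and $E_0J_0=0$. Thus $Q_0S_0J_0=\lambda I$. Take $J=\pi J_0$ and $Q=Q_0\pi^\dagger$. ∎

**Proof of Theorem A for $R$.** Choose nonzero pairwise orthogonal projections $g_n\in R$. Each $g_nRg_n$ is isomorphic to $R$. So $x\mapsto\sum_ng_nxg_n$ is a completely contractive projection of $L_p(R)$ onto a copy of $\ell_p(L_p(R))$. Apply Proposition 3 and Lemma 1. ∎

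**Proof of Theorem B.** By a theorem of Kirchberg [Ki] (see also [Ro]), every separable nuclear C\*-algebra not of type I is completely isomorphic to $\mathfrak A$. So it suffices to treat $\mathfrak A$.

The projections $g_n=e_{11}^{\otimes(n-1)}\otimes e_{22}$ are pairwise orthogonal, and $g_n\mathfrak Ag_n\cong\mathfrak A$. Let $\varphi$ be the infinite product of the states $x\mapsto x_{11}$. Then $\varphi(g_n)=0$, and $g_nag_n=\varphi(a)g_n$ whenever $a\in A_m$ and $n>m$. Therefore
$$a\longmapsto\sum_ng_n\big(a-\varphi(a)1\big)g_n$$
is a completely bounded projection of $\mathfrak A$ onto a copy of $c_0(\mathfrak A)$. Apply Proposition 3 and Lemma 1. ∎

## 4. The hyperfinite $\mathrm{II}_\infty$ factor

Let $X=L_p(B(\ell_2)\bar\otimes R)$ with $1\le p<\infty$. We regard its elements as matrices with entries in $L_p(R)$. Let $X_0$ be the same space with rows relabelled $1,3,5,\dots$ and columns relabelled $2,4,6,\dots$.

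Let $\Pi$ be the triangular truncation on $X_0$ that keeps the entries $(i,j)$ with $i<j$. It is bounded for $1<p<\infty$ (see [PX]).

**Proposition 4.** Let $T\in B(X)$ and $\varepsilon>0$. There are contractions $J:X_0\to X$ and $Q:X\to X_0$ with $QJ=I$ and $\|QTJ-S_0\|\le\varepsilon$, where for suitable scalars $\lambda,\lambda'$,
$$S_0=\lambda\Pi+\lambda'(I-\Pi)\ \text{ if }p>1,\qquad S_0=\lambda I\ \text{ if }p=1 .$$

*Proof.* For $r,c,r',c'\in\mathbb N$, define a form of norm at most $\|T\|$ on $\mathcal A$ by
$$\beta_{rc;r'c'}(x,y)=\tau\big(y\,[T(e_{rc}\otimes x)]_{r'c'}\big).$$

**Step 1: the form of the embedding.** We will choose integers $s_1<s_2<\cdots$ and unital embeddings $\rho_n:M_2\otimes M_2\to B_{n-1}'\cap\mathcal A$. As before, $B_0=\mathbb C$, and $B_n$ is generated by $B_{n-1}$ and the range of $\rho_n$. Put
$$z_n=\rho_n(\sigma\otimes1),\qquad \pi(x_1\otimes\dots\otimes x_n)=\prod_{m\le n}\rho_m(1\otimes x_m).$$
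The $z_n$ are self-adjoint unitaries that commute with each other and with the range of $\pi$.

Extend $\pi$ to $R$. Let $\pi^\dagger=\pi^{-1}E_{\pi(R)}$, where $E_{\pi(R)}$ is the trace-preserving conditional expectation. For $i$ odd and $j$ even, define
$$J(e_{ij}\otimes x)=e_{s_is_j}\otimes z_i\pi(x)z_j,\qquad [QZ]_{ij}=\pi^\dagger(z_iZ_{s_is_j}z_j).$$
These maps are composed of $\mathrm{id}\otimes\pi$, $\mathrm{id}\otimes\pi^\dagger$ and multiplications by partial isometries. So they are contractions, and $QJ=I$. For $x,y\in\mathcal A$,
$$\tau\big(y\,[QTJ(e_{ij}\otimes x)]_{kl}\big)=\beta_{s_is_j;s_ks_l}(z_iz_j\pi x,\ z_kz_l\pi y).\tag{7}$$

**Step 2: the data at stage $n$.** Suppose $s_m$ and $\rho_m$ have been chosen for $m\le n$. Consider quadruples $q=(i,j;k,l)$ with $i,k$ odd and $j,l$ even. Call $q$ *$n$-admissible* if every index larger than $n$ that occurs in $q$ occurs twice. The $n$-admissible quadruples fall into finitely many *$n$-classes*:

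- (a) singletons, with all four indices at most $n$;
- (b) $\{(i,j;i,l):i>n\}$ for fixed $j,l\le n$;
- (c) $\{(i,j;k,j):j>n\}$ for fixed $i,k\le n$;
- (d) the two sets $\{(i,j;i,j):n<i<j\}$ and $\{(i,j;i,j):n<j<i\}$.

Every $n$-class is a union of $(n+1)$-classes.

For $n$-admissible $q$, let $\gamma_{n,q}$ be the coherent family obtained from $\widehat\beta_{s_is_j;s_ks_l}$ by sending each unchosen variable $s_m$, $m>n$, to infinity along $\omega$. If there are two such variables, the inner limit is taken in the one with the larger subscript.

For every $q$, put
$$v_{n,q}=\prod_{m\in\{i,j\},\,m\le n}z_m,\qquad v'_{n,q}=\prod_{m\in\{k,l\},\,m\le n}z_m .$$
For $n$-admissible $q$, define $F_{n,q}$ on $A_n$ by
$$\tau(yF_{n,q}x)=\gamma_{n,q}^{B_n}(v_{n,q}\pi x,\ v'_{n,q}\pi y).$$
In case (a), define $P_{n,q}$ by the same formula with $\beta_{s_is_j;s_ks_l}$ in place of $\gamma^{B_n}_{n,q}$. In cases (b)–(d), put $P_{n,q}=F_{n,q}$. These data depend only on the $n$-class of $q$. If $q$ is not $n$-admissible, put $P_{n,q}=F_{n,q}=0$.

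**Step 3: for $p=1$, the two classes in (d) carry the same data.** Let $x,y\in\mathcal A$ be contractions. The map
$$Z\longmapsto(\mathrm{id}\otimes\tau)\big((1\otimes y)T(Z\otimes x)\big)$$
has norm at most $\|T\|$ on the trace class. Average its conjugates by left and right multiplications by diagonal sign matrices. This shows that $(\beta_{rc;rc}(x,y))_{r,c}$ is a Schur multiplier of norm at most $\|T\|$.

That bound is preserved by averages and pointwise limits. So $(\widehat\beta^B_{rc;rc}(a,b))_{r,c}$ is a bounded Schur multiplier for all $B$ and $a,b\in B$.

By Grothendieck's characterization [Pi, Ch. 5], a bounded Schur multiplier has the form $\langle\xi_r,\eta_c\rangle$ for bounded sequences in a Hilbert space. Both iterated $\omega$-limits then equal the inner product of the weak limits. This proves the claim. For $p=1$, we merge the two sets in (d) into one class.

**Step 4: the approximating operators.** For an $n$-class $\kappa$, define
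$$V_\kappa(e_{ij}\otimes x)=\sum_{(k,l):\,(i,j;k,l)\in\kappa}e_{kl}\otimes x .$$
In cases (a)–(c), and for the merged class when $p=1$, this map has the form $Z\mapsto aZb$ with contractive scalar matrices $a,b$. In case (d) with $p>1$, it is such a map composed with $\Pi$ or $I-\Pi$. Thus
$$S_n=\sum_{\kappa}V_\kappa\circ\Big(\mathrm{id}\otimes\big[P_{n,\kappa}E_n+F_{n,\kappa}(I-E_n)\big]\Big)$$
is a bounded operator on $X_0$. For $n=0$ only case (d) occurs, so $S_0$ has the form in the statement.

Put $t=n+1$. Let $\Theta_q,\Delta_q$ be the errors (5) between $(P_{n,q},F_{n,q})$ and $(P_{t,q},F_{t,q})$. They are constant on $t$-classes, and (6) gives
$$S_t-S_n=\sum_{t\text{-classes }\kappa}V_\kappa\circ\Big(\mathrm{id}\otimes\big[\Theta_\kappa E_t+\Delta_\kappa(I-E_t)\big]\Big).\tag{8}$$

**Step 5: the inductive choice.** We show that all the errors in (8) can be made arbitrarily small. Fix $\delta>0$.

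Suppose $q$ is $t$-admissible and $t$ occurs twice in $q$. Then $q$ is $n$-admissible, and our ordering of the limits gives $\gamma_{n,q}=\lim_{s_t\to\omega}\gamma_{t,q}$. There are finitely many classes and $B_n$ is finite-dimensional. So we can choose $s_t>s_n$ such that, for all such $q$,
$$\|\gamma_{t,q}^{B_n}-\gamma_{n,q}^{B_n}\|<\delta.\tag{9}$$

Now choose $\rho_t$ by Lemma 2 with $B=B_n$ and $d=4$. Apply the lemma to the finitely many families $\gamma_{t,q}$ and to the forms $\beta_{s_is_j;s_ks_l}$ with $i,j,k,l\le t$.

Let $q$ be $t$-admissible. Test $P_{t,q}$ and $F_{t,q}$ on $a\otimes x$ and $b\otimes y$, where $a,b\in A_n$ and $x,y\in M_2$ are contractions. The defining forms are evaluated at
$$(v_{n,q}\pi a)\,\rho_t(\tilde x)\quad\text{and}\quad(v'_{n,q}\pi b)\,\rho_t(\tilde y).$$
Here $\tilde x=\sigma\otimes x$ if $t\in\{i,j\}$, and $\tilde x=1\otimes x$ otherwise. The element $\tilde y$ is defined in the same way using $\{k,l\}$. By parity, $t$ cannot be both a row index and a column index. There are three cases, in which the constants in $O(\delta)$ depend only on $n$.

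*The index $t$ does not occur in $q$.* Then $\gamma_{t,q}=\gamma_{n,q}$, and (F) gives $\Delta_q=O(\delta)$. If all indices are at most $n$, then (P) gives $\Theta_q=O(\delta)$. Otherwise $P=F$ at both stages, so $\Theta_q=\Delta_q$.

*The index $t$ occurs once.* Then $q$ is not $n$-admissible, so $P_{n,q}=F_{n,q}=0$. Also $\tau(\tilde x\tilde y)=\tau(\tilde x)\tau(\tilde y)=0$. By (P) and (F), both $P_{t,q}$ and $F_{t,q}$ are $O(\delta)$.

*The index $t$ occurs twice.* Then $P_{n,q}=F_{n,q}$. Also $\tau(\tilde x)=\tau(\tilde y)=0$ and $\tau(\tilde x\tilde y)=\tau(xy)$. By (P), (F) and (9), both $P_{t,q}$ and $F_{t,q}$ equal $F_{n,q}\otimes\mathrm{id}+O(\delta)$.

In all three cases $\Theta_q$ and $\Delta_q$ are $O(\delta)$. By (8), we can arrange $\|S_{n+1}-S_n\|\le2^{-n-1}\varepsilon$.

**Step 6: the limit.** The $S_n$ converge in norm to an operator $S$ with $\|S-S_0\|\le\varepsilon$. Fix $q$ and $x,y\in\mathcal A$. For large $n$,
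$$\tau\big(y\,[S_n(e_{ij}\otimes x)]_{kl}\big)=\tau(yP_{n,q}x),$$
which is the right side of (7). Hence $S=QTJ$. ∎

**End of the proof of Theorem A.** For $p=1$, Proposition 4 gives scalar reduction directly.

For $1<p<\infty$, let $Y=\Pi X_0$. Then
$$\|\Pi QTJ|_Y-\lambda I_Y\|\le\|\Pi\|\,\varepsilon .$$
So it suffices to show that $X$ is isomorphic to a complemented subspace of $Y$. We use transposition, as is classical for the Schatten classes.

In the original labelling, $Y$ is the space of upper triangular matrices in $X$. The transposes on $B(\ell_2)$ and on the algebras $A_n$ induce a trace-preserving \*-antiautomorphism of $B(\ell_2)\bar\otimes R$, and hence an isometry $\theta$ of $X$. The map
$$X\to Y\oplus Y,\qquad Z\mapsto\big(\Pi Z,\ \theta(I-\Pi)Z\big)$$
has the bounded left inverse $(Z_1,Z_2)\mapsto Z_1+\theta^{-1}Z_2$. Moreover $Y\oplus Y$ embeds complementably in $Y$, as the two principal submatrices indexed by the odd and by the even integers. This proves scalar reduction, with a constant depending only on $p$.

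Finally, for every $p$, a partition of $\mathbb N$ into infinitely many infinite sets gives a complemented block-diagonal copy of $\ell_p(X)$ in $X$. Lemma 1 applies. ∎

## 5. Factors and their preduals

For the operator norm, a corner can replace the random subalgebra. The next proposition is a noncommutative counterpart of the localization arguments for $L_1$ in [ES, Ka].

**Proposition 5.** Let $M$ be a nonzero von Neumann algebra, let $T\in B(M)$ be any bounded operator, and let $\varepsilon>0$. There are a nonzero projection $g\in M$ and a scalar $\lambda$ with
$$\|gT(x)g-\lambda x\|\le\varepsilon\|x\|\qquad(x\in gMg).$$

*Proof.* We identify pure states of a corner $eMe$ with pure states $\varphi$ of $M$ satisfying $\varphi(e)=1$. We need the following form of excision.

(∗) *For such a $\varphi$, a finite set $\mathcal F\subset eMe$ and $\eta>0$, there is a nonzero projection $f\le e$ with $\|fxf-\varphi(x)f\|<\eta$ for all $x\in\mathcal F$.*

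Indeed, for any $\eta'\in(0,1)$, the excision theorem [AAP] gives a positive $h\in eMe$ of norm one with $\|h(x-\varphi(x)e)h\|<\eta'$ for all $x\in\mathcal F$. The spectral projection $f=1_{[1-\eta',1]}(h)$ is nonzero and satisfies $\|fh-f\|\le\eta'$. A small enough $\eta'$ gives (∗).

Put $\delta=\varepsilon/6$.

**Claim.** There is a nonzero projection $e$ such that $|\varphi(Tx)|\le\delta\|x\|$ whenever $\varphi$ is a pure state of $eMe$ and $x\in eMe$ satisfies $\varphi(x)=0$.

Suppose not. We construct nonzero projections $1=e_1\ge e_2\ge\cdots$. Given $e_n$, choose a pure state $\varphi$ of $e_nMe_n$ and a contraction $y_n\in e_nMe_n$ such that $\varphi(y_n)=0$ and $\varphi(Ty_n)$ is real and larger than $\delta$. Apply (∗) to $y_n$ and $e_nT(y_n)e_n$ to obtain $e_{n+1}$. Put
$$x_n=y_n-e_{n+1}y_ne_{n+1}.$$
Then $e_{n+1}T(x_n)e_{n+1}$ is within $\eta(1+\|T\|)$ of $\varphi(Ty_n)e_{n+1}$. Taking $\eta$ small, we get
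$$\operatorname{Re}\big(e_{n+1}T(x_n)e_{n+1}\big)\ge\delta e_{n+1}.\tag{10}$$

The projections $d_n=e_n-e_{n+1}$ are pairwise orthogonal, and
$$x_n=d_ny_n+e_{n+1}y_nd_n .$$
The first summands are contractions with orthogonal left supports. The second summands are contractions with orthogonal right supports. Hence $\|\sum_{n\le N}x_n\|\le2\sqrt N$.

Compress (10) by $e_{N+1}$ and sum over $n\le N$. This gives $N\delta\le2\|T\|\sqrt N$, which fails for large $N$. The claim follows.

Now let $x\in eMe$ and let $\varphi$ be a pure state of $eMe$. Applying the claim to $x-\varphi(x)e$ gives
$$|\varphi(Tx)-\varphi(x)\varphi(Te)|\le2\delta\|x\| .$$
By (∗), there are a nonzero projection $g\le e$ and a scalar $\lambda$ with $\|gT(e)g-\lambda g\|<\delta$. Thus $|\varphi(Tx-\lambda x)|\le3\delta\|x\|$ for all $x\in gMg$ and all pure states $\varphi$ of $gMg$. Pure states norm the self-adjoint elements, so $\|gT(x)g-\lambda x\|\le6\delta\|x\|$. ∎

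**Proof of Theorem C.** For every nonzero projection $g\in M$, there are normal contractions $J_g:M\to gMg$ and $Q_g:M\to M$ with
$$Q_gJ_g=I,\qquad Q_g(z)=Q_g(gzg).$$
In case 1, take an isometry $s$ with $ss^*=g$, and put $J_gx=sxs^*$ and $Q_gz=s^*zs$. In case 2, choose $f\le g$ and a unital embedding $J_g:M\to fMf$. Put $Q_gz=J_g^{-1}E(fzf)$, where $E$ is the trace-preserving conditional expectation of $fMf$ onto $J_g(M)$.

For $T\in B(M)$, Proposition 5 gives $g$ and $\lambda$ with $\|Q_gTJ_g-\lambda I\|\le\varepsilon$. For $T\in B(M_*)$, apply this to $T^*$ and take preadjoints. So both $M$ and $M_*$ have scalar reduction with constant $1$.

Finally, choose nonzero pairwise orthogonal projections $g_n\in M$. The maps
$$(x_n)\mapsto\sum_nJ_{g_n}x_n,\qquad z\mapsto(Q_{g_n}z)_n$$
are normal contractions whose composition is the identity of $\ell_\infty(M)$. Hence $M$ contains a complemented copy of $\ell_\infty(M)$, and $M_*$ contains a complemented copy of $\ell_1(M_*)$. Lemma 1 completes the proof. ∎

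## References

[AA] A. Acuaviva, P. Acuaviva, *Mathematical discovery in the wild: AI-guided proofs in Banach space theory*, arXiv:2607.17388.

[AAP] C. Akemann, J. Anderson, G. Pedersen, *Excising states of C\*-algebras*, Canad. J. Math. 38 (1986).

[AEO] D. Alspach, P. Enflo, E. Odell, *On the structure of separable $\mathcal L_p$ spaces $(1<p<\infty)$*, Studia Math. 60 (1977).

[AK] A. Acuaviva, T. Kania, *Primariness and the primary factorisation property*, arXiv:2605.21711.

[Ara] J. Arazy, *A remark on complemented subspaces of unitary matrix spaces*, Proc. Amer. Math. Soc. 79 (1980).

[Ari] A. Arias, *Nest algebras in $c_1$*, arXiv:math/9402209.

[Bl] G. Blower, *The Banach space $B(\ell^2)$ is primary*, Bull. London Math. Soc. 22 (1990).

[CS] E. Christensen, A. Sinclair, *Completely bounded isomorphisms of injective von Neumann algebras*, Proc. Edinburgh Math. Soc. 32 (1989).

[ES] P. Enflo, T. Starbird, *Subspaces of $L^1$ containing $L^1$*, Studia Math. 65 (1979).

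[GHZ] C. Gao, J. Huang, Y. Zhu, *Banach isomorphism between separable $L_p$-spaces, $1\le p\ne2<\infty$, associated with hyperfinite type III von Neumann algebras*, arXiv:2611.13507.

[HRS] U. Haagerup, H. Rosenthal, F. Sukochev, *Banach embedding properties of non-commutative $L^p$-spaces*, Mem. Amer. Math. Soc. 163 (2003), no. 776.

[HS] J. Huang, F. Sukochev, *$L_p$-spaces, $0\le p\ne2<\infty$, associated with type III and semifinite von Neumann algebras are not isomorphic*, arXiv:2610.11055.

[Ka] N. Kalton, *The endomorphisms of $L_p$ $(0\le p\le1)$*, Indiana Univ. Math. J. 27 (1978).

[Ki] E. Kirchberg, *On subalgebras of the CAR-algebra*, J. Funct. Anal. 129 (1995).

[KM] K. Konstantos, P. Motakis, *Orthogonal factors of operators on the Rosenthal $X_{p,w}$ spaces and the Bourgain–Rosenthal–Schechtman $R^p_\omega$ space*, arXiv, January 2024.

[Le] R. Lechner, *Dimension dependence of factorization problems: Hardy spaces and $SL_n^\infty$*, Israel J. Math. 232 (2019).

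[LMMS] R. Lechner, P. Motakis, P. F. X. Müller, Th. Schlumprecht, *The space $L_1(L_p)$ is primary for $1<p<\infty$*, Forum Math. Sigma 10 (2022).

[LP] J. Lindenstrauss, A. Pełczyński, *Contributions to the theory of the classical Banach spaces*, J. Funct. Anal. 8 (1971).

[Ma] B. Maurey, *Sous-espaces complémentés de $L^p$, d'après P. Enflo*, Séminaire Maurey–Schwartz 1974–75.

[Me] E. Meckes, *The Random Matrix Theory of the Classical Compact Groups*, Cambridge Univ. Press, 2019.

[Pi] G. Pisier, *Similarity Problems and Completely Bounded Maps*, Lecture Notes in Math. 1618, 2nd ed., 2001.

[PX] G. Pisier, Q. Xu, *Non-commutative $L^p$-spaces*, Handbook of the Geometry of Banach Spaces, vol. 2, 2003.

[Ro] H. Rosenthal, *Banach and operator space structure of C\*-algebras*, Contemp. Math. 321 (2003).

[Vo] D. Voiculescu, *Circular and semicircular systems and free product factors*, Progr. Math. 92 (1990).
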